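\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\newtheorem{con}[thm]{Conjecture}
\newtheorem*{assa}{Assumption A}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\LL}{\mathbb L}
\renewcommand{\P}{\mathbb P}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\la}{\lambda}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trd}{tr.d.}

\begin{document}

\title[Zariski dense orbits on threefolds]{Zariski dense orbits for rational self-maps of threefolds}
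\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant rational self-map of a threefold over an algebraically closed field of characteristic $0$, with first dynamical degree larger than $1$. We show that either $f$ has a nonconstant invariant rational function, or some closed point has a Zariski dense orbit. In particular, the Zariski dense orbit conjecture holds for every non-birational self-map of every threefold.

The main step holds in all dimensions. If a non-birational self-map of a variety of dimension $d$ does not have $d-1$ algebraically independent invariant functions, then the orbit of some closed point is not contained in a curve. The proof uses $p$-adic backward orbits to construct divisors of periodic points, and then uses these divisors to bound the degrees of totally invariant curves.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

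Throughout, $\bk$ is an algebraically closed field of characteristic $0$, and $f:X\dashrightarrow X$ is a dominant rational self-map of a variety of dimension $d$ over $\bk$. We write $\bk(X)^f$ for the field of rational functions $\varphi$ with $\varphi\circ f=\varphi$. We write $d_f$ for the topological degree of $f$ and $\la_i(f)$ for its dynamical degrees. Recall that $\la_d(f)=d_f$, and that $\la_1(f)>1$ whenever $d_f\geq 2$.

\subsection{Zariski dense orbit conjecture}
The following statement is due to Medvedev and Scanlon \cite{MS} and to Amerik, Bogomolov and Rovinsky \cite{ABR}. It grew out of a conjecture of Zhang \cite{Zh}.

\begin{con}\label{con}
If $\bk(X)^f=\bk$, then some point of $X(\bk)$ has a well-defined and Zariski dense orbit.
\end{con}

Xie \cite{Xie} proved it for endomorphisms of smooth projective surfaces. Our main result concerns dimension three, and the map is only assumed to be rational.

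\begin{thm}\label{thmthree}
Assume that $\dim X=3$, $\la_1(f)>1$ and $\bk(X)^f=\bk$. Then every nonempty Zariski open subset of $X$ contains the well-defined and Zariski dense orbit of a point of $X(\bk)$.
\end{thm}

Thus Conjecture \ref{con} holds, in the strong form proposed in \cite{Xie}, for all self-maps of threefolds except possibly the birational ones with $\la_1=1$. Since an orbit is defined over a single finitely generated field, we obtain potential density of rational points.

\begin{cor}
Let $X$ be a geometrically irreducible threefold over a number field $K$. Assume that $X_{\overline K}$ has a dominant rational self-map with $\la_1>1$ and without nonconstant invariant rational functions. Then $X(L)$ is Zariski dense for some finite extension $L$ of $K$.
\end{cor}

\subsubsection{Historical note}
Over uncountable fields, Conjecture \ref{con} is a theorem of Amerik and Campana \cite{AC}. Over countable fields, the known cases include split polynomial maps \cite{MS}, self-maps of abelian varieties \cite{GS}, polynomial maps of the plane \cite{XieA2}, endomorphisms of projective surfaces \cite{Xie,JXZ}, and endomorphisms of $(\P^1)^N$ (Tucker and Xie \cite[Appendix B]{Xie}).

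In dimension three, Bell, Ghioca, Reichstein and Satriano \cite{BGRS} studied minimal threefolds of nonnegative Kodaira dimension. For non-invertible endomorphisms of smooth projective threefolds, Meng and Zhang \cite{MZ} reduced the conjecture to terminal threefolds having only Fano contractions. Building on work of Matsuzawa and Wang \cite{MW}, Matsuzawa and Xie \cite{MX} proved it for birational self-maps of threefolds over $\overline{\Q}$ with $\la_1>1$. Up to a specialization argument, the birational case of Theorem \ref{thmthree} is their theorem. The subject of this paper is the non-birational case.

\subsection{Orbits which are not contained in curves}
Amerik \cite{Am} showed that a map of infinite order has a closed point with infinite orbit. For non-birational maps, we raise the dimension of the orbit closure from one to two. This holds in any dimension and under the weakest possible hypothesis.

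\begin{thm}\label{thmcurve}
Assume that $d_f\geq 2$ and $\trd_{\bk}\bk(X)^f\leq d-2$. Let $U\subseteq X$ be a nonempty Zariski open subset. Then there are $m\geq 1$ and a point $x\in X(\bk)$ with the following properties.
\begin{enumerate}
\item[(i)] The $f$-orbit of $x$ is well defined and contained in $U$.
\item[(ii)] The Zariski closure $Z$ of the $f^m$-orbit of $x$ is irreducible, and $f^m|_Z$ has topological degree $d_f^m$.
\item[(iii)] $\dim Z\geq 2$.
\end{enumerate}
\end{thm}

Together with a theorem of Cantat and with \cite{MX}, this gives the next result, whose case $d=3$ is Theorem \ref{thmthree}.

\begin{cor}\label{corcodim}
Assume that $d\geq 3$, $\la_1(f)>1$ and $\bk(X)^f=\bk$. Then every nonempty Zariski open subset of $X$ contains the orbit of a point of $X(\bk)$ whose Zariski closure $Z$ satisfies $Z=X$ or $2\leq \dim Z\leq d-2$.
\end{cor}

It is asked in \cite[Section 1]{Xie} whether the absence of invariant functions survives specialization to some algebraic parameter. Theorem \ref{thmcurve} answers this for families of non-birational surface maps.

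\begin{cor}\label{corspec}
Let $X\to B$ be a dominant morphism whose geometric generic fiber is an irreducible surface. Assume that $d_f\geq2$ and $\bk(X)^f=\bk(B)$. Then for a Zariski dense set of $b\in B(\bk)$, the induced self-map of $X_b$ has a $\bk$-point with Zariski dense orbit.
\end{cor}

\begin{exe}
The main difficulty already appears for the skew products
$$f(t,y)=(g(t),h_t(y))$$
of $\P^1\times\P^2$, where $\deg g\geq 2$ and the $h_t$ are birational of degree at most $\deg g$. Here $\la_1(f)=\la_3(f)=\deg g$. A rational solution of the equation $y(g(t))=h_t(y(t))$ gives an invariant curve on which $f$ has the same topological degree and the same first dynamical degree as on the whole threefold. So neither counting preimages nor measuring the growth of heights can show that an orbit avoids such curves. A priori there may be countably many of them, of unbounded degree.
\end{exe}

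\subsubsection{Strategy}
Call an invariant subvariety \emph{full} if the restriction of $f$ to it has topological degree $d_f$. Applying Hilbert's irreducibility theorem inside an invariant $p$-adic polydisc, we find a $p$-adically dense set of points whose orbit closures are full. If Theorem \ref{thmcurve} fails, all these closures are curves. We show in three steps that their degrees are bounded, and this produces $d-1$ invariant functions.

First, fix one full curve $Z$ and a large prime $p$. A full curve $Z'$ which is $p$-adically close to $Z$ at one point stays close to $Z$ along a whole backward orbit. This orbit visits infinitely many residue classes. So the shape of $Z'$ in the initial residue class is the same as in a generic one, namely a union of open discs, however large the degree of $Z'$ may be. Such a disc contains a periodic point. As $Z'$ varies, these points are Zariski dense in a divisor $P$ consisting of periodic points.

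Second, the existence of infinitely many such divisors forces $\la_2(f)\leq d_f$. The Hodge index theorem then shows that general full curves are almost numerically proportional on every birational model of $X$. Consequently their contact with the generic part of $P$ is at least a fixed multiple of their degree.

Third, a point of a full curve with high contact with $P$ is either a transverse fixed point of a given iterate, or a parabolic periodic point. A self-map of a curve of degree $d_f$ has at most $2d_f-2$ parabolic cycles. So among $2d_f-1$ divisors $P$, there is one with which the contact is bounded.

Several ingredients come from earlier work. Invariant polydiscs go back to \cite{BGT,Am}. They are combined with Hilbert's theorem in \cite{Xie}, where backward orbits on invariant curves also play a role. The lifting of periodic points from the special fiber is in the spirit of \cite{Fa}. The second step uses Xie's recursive inequality, and applying it to periodic curves is an idea from \cite{XieRec,MW}. Our Hodge index estimate is a variant of the spectral gap arguments of Boucksom, Favre and Jonsson \cite{BFJ} and of Dang and Favre \cite{DF}.

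\subsection{Further problems}
We do not prove Conjecture \ref{con} for birational self-maps of threefolds with $\la_1=1$. For these maps the backward orbit of a periodic point is finite, so the first step above is not available. In higher dimension, orbit closures whose dimension and codimension are both at least two remain to be excluded. We also do not obtain the adelic form of the conjecture stated in \cite{Xie}, because the points supplied by Hilbert's theorem need not fill an adelic open set.

\subsection{Organization of the paper}
Section \ref{secfull} constructs full orbit closures. Sections \ref{secper}, \ref{secdeg} and \ref{secloc} carry out the three steps. Section \ref{secproof} proves the results stated above.

\subsection{Notation and terminology}
\begin{itemize}
\item Varieties and curves are irreducible and reduced. Hypersurfaces may be reducible.
\item $O_f(x)$ is the forward orbit of $x$, and $f(Z)$ is the strict transform of a subvariety $Z$.
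\item $E_f$ is the largest open subset of $X$ on which $f$ is defined and \'etale.
\item $\C_p^\circ$ is the valuation ring of $\C_p$, and $\C_p^n$ carries the maximum norm. In Section \ref{secper}, a bar denotes reduction.
\item Our statements are birational, and the data descend to the algebraic closure of a finitely generated field. So from now on \emph{$X$ is smooth and projective, and $\trd_{\Q}\bk<\infty$}.
\item $H$ is a very ample divisor on $X$. Degrees of subvarieties are taken with respect to $H$.
\end{itemize}

\section{Full subvarieties}\label{secfull}

For a separated \'etale morphism, the number of geometric points in a fiber is lower semicontinuous. So every fiber of an \'etale morphism of varieties has at most as many points as the generic fiber. In particular, the fibers of $f:E_f\to X$ have at most $d_f$ points.

\begin{defi}
A subvariety $Z\subseteq X$ is \emph{full} for $f$ if it meets $E_f$, $f(Z)=Z$, and $f|_Z$ has topological degree $d_f$.
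\end{defi}

A subvariety which is full for $f$ is full for every iterate. If $d_f\geq2$, a point is never full.

\begin{lem}\label{lemsat}
Let $Z$ be a subvariety which meets $E_f$, and assume that $Z\dashrightarrow f(Z)$ has degree $d_f$. Then $E_f\cap f^{-1}(f(Z))=E_f\cap Z$.
\end{lem}

\begin{proof}
Every component of the left hand side dominates $f(Z)$, since $f$ is \'etale. The fiber over the generic point of $f(Z)$ has at most $d_f$ geometric points, and $Z$ already supplies $d_f$ of them.
\end{proof}

We use Cantat's theorem \cite{Ca} in the form given in \cite[Theorem 1.1]{BMT}.

\begin{thm}\label{thmcantat}
If $\bk(X)^f=\bk$, then only finitely many hypersurfaces $S\subseteq X$ satisfy $E_f\cap f^{-1}(S)=E_f\cap S$.
\end{thm}

\subsection{Invariant polydiscs}
Let $F$ be an iterate of $f$. An \emph{invariant polydisc} for $F$ consists of an embedding $\bk\subseteq\C_p$, an open subset $V\subseteq E_F(\C_p)$ analytically isomorphic to $(\C_p^\circ)^d$, and an analytic action $\Phi:\C_p^\circ\times V\to V$ of $(\C_p^\circ,+)$ with $\Phi(1,\cdot)=F|_V$.

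Let $U\subseteq E_f$ be a nonempty Zariski open subset. By \cite[Proposition 3.24]{Xie}, applied to $f:U\dashrightarrow U$, some iterate of $f$ has an invariant polydisc all of whose points have their $f$-orbits in $U$.

\begin{pro}\label{prohilbert}
Let $V$ be an invariant polydisc for $F$, and let $\Omega\subseteq V$ be a nonempty open subset. There is $x\in\Omega\cap X(\bk)$ such that the Zariski closure of $O_F(x)$ is irreducible, smooth at $x$, and full for $F$.
\end{pro}

\begin{proof}
Choose dense Zariski open subsets $X_1,X_2\subseteq X$ and $X_3\subseteq\A^d$ with finite \'etale morphisms
$$X_1\xrightarrow{\ F\ }X_2\xrightarrow{\ \rho\ }X_3.$$
The set $\rho(\Omega\cap X_2(\C_p))$ is open and nonempty. So it contains $a+p^N\Z^d$ for some $a\in\overline{\Q}^d$ and $N\geq0$. Let $K$ be a finitely generated field with $\overline K=\bk$ over which these data are defined. Every Hilbert subset of $K^d$ contains a point of $\Z^d$ \cite[Chapter 9]{La}. Hence there is $b\in X_3(K)\cap(a+p^N\Z^d)$ such that $\Gal(\bk/K)$ acts transitively on the fiber of $\rho\circ F$ over $b$. Pick $x\in\Omega$ above $b$. Then $x\in X(\bk)$, and $\Gal(\bk/K(x))$ acts transitively on $X_1\cap F^{-1}(x)$. This set has $d_F$ elements, so it equals $E_F\cap F^{-1}(x)$.

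Let $Z$ be the Zariski closure of $O_F(x)$. A nonzero analytic function on the closed unit disc has finitely many zeros. So $Z$ is also the Zariski closure of $\Phi(\C_p^\circ,x)$, and it is irreducible. Clearly $F(Z)=Z$. We use the following observation twice.
\begin{itemize}
\item[$(*)$] If $z\in Z\cap E_{F^n}$ and $Z$ is smooth at $F^n(z)$, then $Z$ is smooth at $z$ and $F^n|_Z$ is \'etale at $z$.
\end{itemize}
Indeed, near $z$ the preimage of $Z$ under $F^n$ is smooth of dimension $\dim Z$ and contains $Z$, so it equals $Z$.

Some point of $O_F(x)$ is a smooth point of $Z$, so $x$ is one by $(*)$. The point $\Phi(-1,x)$ belongs to $Z\cap E_F\cap F^{-1}(x)$. Since $Z$ is defined over $K(x)$, it contains all the $d_F$ points of $E_F\cap F^{-1}(x)$. By $(*)$, the map $F|_Z$ is \'etale at each of them. So its degree is at least $d_F$, and hence equal to $d_F$.
\end{proof}

\subsection{The standing assumption}
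In Sections \ref{secper}--\ref{secloc} we assume that $d\geq2$ and that the following holds.

\begin{assa}
We have $\delta:=d_f\geq2$, and the union of the full curves for $f$ is Zariski dense. Moreover, there is a nonempty Zariski open subset $U_0\subseteq E_f$ with this property: if $x\in X(\bk)$, $O_f(x)\subseteq U_0$, $m\geq 1$, and the Zariski closure of $O_{f^m}(x)$ is full for $f^m$, then this closure is a curve.
\end{assa}

A statement holds for a \emph{general full curve} if it holds for all full curves for $f$ which are not contained in some fixed proper Zariski closed subset. For a full curve $Z$, let $C_Z$ be its normalization and let $g_Z:C_Z\to C_Z$ be the induced map. It has degree $\delta$, so $C_Z$ has genus at most one.

\section{Periodic divisors}\label{secper}

\begin{defi}
A prime divisor $P\subseteq X$ is \emph{pointwise periodic} if the orbit of its generic point stays in $E_f$ and $f^M|_P=\id$ for some $M\geq 1$. We denote by $P^{(n)}$ the Zariski closure of $E_{f^n}\cap f^{-n}(P)$.
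\end{defi}

\begin{pro}\label{proper}
There are infinitely many pointwise periodic divisors $P$ such that
\begin{equation}\label{eqpre}
\limsup_{n\to\infty}\ \delta^{-n}\deg P^{(n)}>0.
\end{equation}
\end{pro}

\begin{proof}[Proof of Proposition \ref{proper}]
Let $U\subseteq U_0$ be a nonempty Zariski open subset. It suffices to find such a divisor which meets $U$. We may shrink $U$ freely.

\medskip
\emph{Step 1: a model over $\Z_p$.}
Choose dense open subsets $U_1,U_2$ such that $f:U_1\to U_2$ is finite \'etale, and assume that $U\subseteq U_1\cap U_2$. Fix a full curve $Z$ which meets $U$. After shrinking $U$ around the generic point of $Z$, there is an \'etale morphism
$$(t,w)=(t,w_1,\dots,w_{d-1}):U\to\A^d$$
with $Z\cap U=\{w=0\}$. By Lemma \ref{lemsat}, $Z\cap U_1$ is the preimage of $Z\cap U_2$. Let $b$ be the number of points of $(Z\cap U_1)\setminus U$.

The map $g_Z$ has infinitely many cycles. So it has a periodic point $o$ whose grand orbit lies in $Z\cap U$. We normalize $t(o)=0$. Every point of this grand orbit has $\delta$ distinct preimages. Hence, for some $n_0\geq1$, there are distinct points $z_0,\dots,z_b\in Z\cap U$ such that $f^{n_0}(z_i)=o$ and $f^{n_0-1}(z_i)$ is not periodic. Let $\Sigma$ be the finite set $\bigcup_iO_f(z_i)$.

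Spread these data out over a finitely generated subring of $\bk$ over which $\bk$ is algebraic. After a localization, we may assume that
\begin{itemize}
\item $X$ is projective, $f:U_1\to U_2$ is finite \'etale, and $(t,w)$ is \'etale;
\item the two descriptions of $Z$ above hold scheme-theoretically;
\item in every geometric fiber, $Z\cap U$ is irreducible and $(Z\cap U_1)\setminus U$ has at most $b$ points;
\item the points of $\Sigma$ are pairwise disjoint sections of $U$.
\end{itemize}
By \cite{Cas}, this ring embeds in $\Z_p$ for some $p\geq3$. Extend the embedding to $\bk\subseteq\C_p$.

\medskip
\emph{Step 2: backward orbits modulo $p$.}
A \emph{chain of length $n$ over $\bar y_0$} is a sequence $\bar y_0,\dots,\bar y_n$ in $\bar U(\overline{\mathbb F}_p)$ with $\bar f(\bar y_{j+1})=\bar y_j$. A chain of given length is determined by its endpoint $\bar y_n$. If $\bar y_0\in\bar Z$, the chain lies in $\bar Z$.

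We claim that, for some $i$, there are $\delta^n$ chains of length $n$ over $\bar z_i$ for every $n$. Otherwise, for each $i$, the endpoint of some chain over $\bar z_i$ has a preimage $\bar c_i\in(\bar Z\cap\bar U_1)\setminus\bar U$. The orbit of $\bar c_i$ visits $\bar z_i$ exactly $n_0$ steps before it first enters the cycle of $\bar o$. So the $b+1$ points $\bar c_i$ are distinct, which is impossible. We conclude that
\begin{equation}\label{eqchain}
\text{for $n\geq n_0$, there are at least $\delta^{n-n_0}$ chains of length $n$ over $\bar o$.}
\end{equation}

For $\bar y\in\bar U(\overline{\mathbb F}_p)$, let $B(\bar y)\subseteq U(\C_p)$ be its residue class. The map $(t,w)$ identifies it with an open polydisc of radius one. Put $B:=B(\bar o)$. Let $\bar y$ be the endpoint of a chain of length $n$ over $\bar o$. By \'etaleness,
\begin{equation}\label{eqiso}
f^n:B(\bar y)\longrightarrow B
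\end{equation}
is an isomorphism, and both it and its inverse are given by power series over $\C_p^\circ$. It pulls the ideal $(w)$ back to the ideal $(w)$. So it preserves the function $\|w\|$.

\medskip
\emph{Step 3: a nearby full curve.}
Let $r$ be the period of $o$. The map $f^r$ acts on $B$ by invertible power series over $\Z_p$ without constant term. Put
$$V:=\{z\in B:\ \|(t(z),w(z))\|\leq|p|\}.$$
In the coordinates $(t/p,w/p)$, the map $f^r|_V$ is congruent modulo $p$ to an invertible linear map. So $F:=f^M$ is congruent to the identity modulo $p$ for some multiple $M$ of $r$. By \cite[Theorem 1]{Po}, $V$ is an invariant polydisc for $F$. The $f$-orbits of the points of $B$ lie in $U$.

Consider the components of dimension at most $d-2$ of
$$\mathrm{Fix}:=\{z\in U\cap E_F:\ F(z)=z\}.$$
There is a nonzero polynomial $Q\in\C_p[w]$ which vanishes on their images under $w$. Let $Q_0$ be its homogeneous part of lowest degree $e$, and scale $Q$ so that $Q_0$ has Gauss norm one. Pick $u\in\C_p^{d-1}$ with $\|u\|=|Q_0(u)|=1$. If $\eta\in\C_p^*$ is small enough, then $|\eta|\leq|p|$ and
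\begin{equation}\label{eqQ}
|Q(w)|=|\eta|^e\neq0\quad\text{whenever}\quad\|w-\eta u\|<|\eta|.
\end{equation}
Apply Proposition \ref{prohilbert} to $\Omega:=\{z\in V:\|w(z)-\eta u\|<|\eta|\}$. By Assumption A, we get a point $x\in\Omega$ whose $F$-orbit is dense in a curve $Z'$ which is full for $F$ and smooth at $x$.

\begin{lem}\label{lemdisc}
There is a point $o'\in Z'(\C_p)\cap B$ such that $F(o')=o'$ and $\|w(o')-w(x)\|<|\eta|$.
\end{lem}

We prove the lemma below. By \eqref{eqQ}, $Q(w(o'))\neq0$. As $F\neq\id$, the point $o'$ lies on a component of $\mathrm{Fix}$ of dimension $d-1$. Its closure $P$ is defined over $\bk$ and meets $U$. It is pointwise periodic, because the orbit of $o'$ lies in $U\subseteq E_f$.

Let $n\geq n_0$ be a multiple of $M$. By \eqref{eqchain} and \eqref{eqiso}, the point $o'$ has at least $\delta^{n-n_0}$ preimages in $E_{f^n}$. They lie on $P^{(n)}$, and by Lemma \ref{lemsat} they lie on $Z'$. Since $F|_{Z'}\neq\id$, we have $Z'\not\subseteq P$, and so $Z'\not\subseteq P^{(n)}$. B\'ezout's inequality gives $\delta^{n-n_0}\leq\deg Z'\cdot\deg P^{(n)}$, which proves \eqref{eqpre}.
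\end{proof}

\begin{proof}[Proof of Lemma \ref{lemdisc}]
We work with analytic spaces over $\C_p$. Let $\nu:C\to Z'$ be the normalization, and let $G:C\to C$ be induced by $F$. Choose a semistable model of $C$ over $\C_p^\circ$ such that $\nu$ extends to a morphism to the model of $X$.

For all but finitely many $\bar y\in\bar U(\overline{\mathbb F}_p)$, the fiber $\bar\nu^{-1}(\bar y)$ is a finite set of smooth points, none of which is the reduction of a zero or a pole of a nonzero function $w_i\circ\nu$. For such $\bar y$, the connected components of $\nu^{-1}(B(\bar y))$ are the formal fibers of these smooth points. They are open unit discs \cite[Section 2]{BL}. On each of them $\nu$ has nonconstant reduction. Moreover $\|w\circ\nu\|$ is constant on each of them, because an analytic function without zeros on an open disc has constant absolute value.

By \eqref{eqchain}, we can choose such a point $\bar y\neq\bar o$ which is the endpoint of a chain over $\bar o$ whose length $n$ is a multiple of $M$. By Lemma \ref{lemsat}, the isomorphism \eqref{eqiso} maps $Z'\cap B(\bar y)$ onto $Z'\cap B$. So it identifies their normalizations $\nu^{-1}(B(\bar y))$ and $\nu^{-1}(B)$.

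Let $D$ be the component of $\nu^{-1}(B)$ which contains the point above $x$. By what precedes, $D$ is an open unit disc with a coordinate $s$ in which
$$\nu(s)=(t(s),w(s))\in\C_p^\circ[[s]]^d$$
has nonconstant reduction, and $\|w(s)\|=\|w(x)\|=|\eta|$ on $D$. So $w(s)/\eta$ has coefficients in $\C_p^\circ$. This has two consequences:
\begin{equation}\label{eqdisc}
\|w(s)-w(x)\|<|\eta|\ \text{ on }D,\qquad\text{and}\qquad \bar w(s)=0.
\end{equation}
In particular, $\bar t(s)$ is nonconstant.

The nonconstant analytic map $\Phi(\cdot,x)$ from the closed unit disc to $Z'\cap B$ lifts to $C$. The image of the lift is connected and contains the points above the smooth points $x$ and $F(x)$. As $G$ preserves $\nu^{-1}(B)$, we get $G(D)\subseteq D$. So $G|_D$ is a series $\gamma(s)\in\C_p^\circ[[s]]$ with $\bar\gamma(0)=0$.

Let $\bar h$ be the germ of $\bar F|_{\bar Z}$ at $\bar o$, written in the coordinate $t$. It is not the identity, since $\bar Z\cap\bar U$ is irreducible and an iterate of $\bar F$ sends $\bar y$ to $\bar o$. Reducing the relation $\nu\circ G=F\circ\nu$ gives $\bar t\circ\bar\gamma=\bar h\circ\bar t$. Hence $\bar\gamma(s)\neq s$. The reduction of $\gamma(s)-s$ is therefore nonzero and vanishes at $0$. By the Newton polygon, $\gamma(s)-s$ has a zero $s_0\in D$. By \eqref{eqdisc}, the point $o':=\nu(s_0)$ has the required properties.
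\end{proof}

\section{Degrees of full curves}\label{secdeg}

\subsection{Divisors on birational models}
A \emph{model} is a smooth projective variety with a birational morphism to $X$. A \emph{class} is a numerical class of $\R$-divisors on some model, identified with its pullbacks to higher models. The pullback $f^*$ acts on classes, and it preserves the nef, big and pseudoeffective ones. We write $D\leq D'$ if $D'-D$ is pseudoeffective. Put
$$H_n:=(f^n)^*H,\qquad \deg_if^n:=(H_n^i\cdot H^{d-i}).$$
Then $\la_i=\lim_n(\deg_if^n)^{1/n}$. The numbers $\mu_i:=\la_i/\la_{i-1}$, $1\leq i\leq d$, are nonincreasing, and their product is $\delta$ \cite{Da}. We set $\mu_{d+1}:=0$.

Let $\Gamma\subseteq X$ be a curve over whose generic point a model carrying $D$ is an isomorphism. We define $(D\cdot\Gamma)$ using the strict transform of $\Gamma$. If $D$ is big, then $(D\cdot\Gamma)\geq0$ for all curves not contained in some proper closed subset. For given $D$ and $n$, the projection formula gives
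\begin{equation}\label{eqproj}
((f^n)^*D\cdot Z)=\delta^n(D\cdot Z)\quad\text{for a general full curve }Z.
\end{equation}

We need three known results.
\begin{enumerate}
\item[(R)] (Xie's recursive inequality \cite[Section 3]{XieRec}.) Let $1\leq r\leq d$ and $0<\zeta<1$. For all large $m$, the class
$$H_{2m}+(\mu_r\mu_{r+1})^mH-(\zeta\mu_r)^mH_m$$
is big.
\item[(S)] (Siu's inequality in codimension two \cite[Section 3]{Da}.) There is a constant $C$, depending only on $(X,H)$, such that
$$(N^2\cdot\Theta)\leq C\,(N^2\cdot H^{d-2})(H^2\cdot\Theta)$$
whenever $N$ is a nef class and $\Theta$ is a product of $d-2$ nef classes.
\item[(D)] (Duality \cite[Theorem 2.2]{BDPP}.) A class $D$ is pseudoeffective if $(D\cdot L_1\cdots L_{d-1})\geq0$ for all nef and big classes $L_1,\dots,L_{d-1}$.
\end{enumerate}

\subsection{The second dynamical degree}

\begin{pro}\label{prolatwo}
We have $\la_2\leq\delta$.
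\end{pro}

\begin{proof}
We first show that $\mu_2\leq1$. Fix a countably infinite set of pointwise periodic divisors, using Proposition \ref{proper}. For this part we may extend the ground field and assume that it is uncountable.

Let $r$ be the largest index with $\mu:=\mu_r>1$. Take $\zeta\in(0,1)$ with $\zeta^2\mu>1$. Take $m$ so large that $(\zeta^2\mu)^m\geq4$ and, by (R), that
$$D:=H_{2m}+\mu^mH-(\zeta\mu)^mH_m$$
is big. Let $Y$ be a proper closed subset containing all the curves on which $D$ is undefined or negative. Let $S$ be a very general intersection of $d-2$ members of $|H|$.

Distinct cycles of divisors have no common member. So all but finitely many of our divisors $P$ satisfy $f^j(P)\not\subseteq Y$ for every $j$. For such $P$, put $\Gamma:=P\cap S$. The maps $f^j$ send the curve $\Gamma$ birationally onto curves which are not contained in $Y$. The positive sequence $a_n:=\deg f^{nm}(\Gamma)$ is periodic and satisfies
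$$a_{n+2}+\mu^ma_n\geq(\zeta\mu)^ma_{n+1}.$$
If $a_{n+1}/a_n>2\zeta^{-m}$, this gives $a_{n+2}/a_{n+1}>(\zeta\mu)^m/2\geq2\zeta^{-m}$. The sequence would then increase forever. Hence $a_1\leq2\zeta^{-m}a_0$, that is,
$$(H_m\cdot\Gamma)\leq2\zeta^{-m}(H\cdot\Gamma).$$

On the other hand, put $c:=\deg_2f^m/(3\deg_1f^m)$. On the preimage of $S$ in a model carrying $H_m$, the class $H_m-cH$ has positive square and positive intersection with the nef class $H_m$. So it is big on this surface, and $(H_m\cdot\Gamma)\geq c(H\cdot\Gamma)$ for all but finitely many curves $\Gamma\subseteq S$. It follows that
$$\deg_2f^m\leq6\zeta^{-m}\deg_1f^m.$$
Letting $m\to\infty$ and then $\zeta\to1$, we get $\mu_2\leq1$.

Now intersect the class in (R), for $r=1$, with a general full curve. By \eqref{eqproj}, we get $\delta^{2m}+\mu_1^m\geq(\zeta\mu_1\delta)^m$ for large $m$. So $\max\{\delta^2,\mu_1\}\geq\mu_1\delta$, which gives $\mu_1\leq\delta$. Thus $\la_2=\mu_1\mu_2\leq\delta$.
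\end{proof}

\subsection{Numerical proportionality}
For a class $D$, put
$$c_n(D):=\frac{((f^n)^*D\cdot H^{d-1})}{\deg_1f^n}.$$

\begin{pro}\label{proprop}
For every class $D$ there is a constant $C_D$ with the following property. For each $n\geq0$, a general full curve $Z$ satisfies
$$\left|\frac{(D\cdot Z)}{\deg Z}-c_n(D)\right|\leq C_D\,\delta^{-n/4}.$$
\end{pro}

\begin{proof}
The constants $C_i$ below do not depend on $n$. Write $D$ as a difference of two nef classes. Both are at most a multiple of $H$, so the sequence $c_n(D)$ is bounded. Put
$$\xi:=(f^n)^*(D-c_n(D)H).$$
Then $(\xi\cdot H^{d-1})=0$, and $\xi=\xi_1-\xi_2$ with $\xi_1,\xi_2$ nef and $\xi_1+\xi_2\leq C_1H_n$. Let $\Theta$ be a product of $d-2$ nef and big classes. By (S) and Proposition \ref{prolatwo},
\begin{equation}\label{eqsq}
|(\xi^2\cdot\Theta)|\leq((\xi_1+\xi_2)^2\cdot\Theta)\leq C_1^2(H_n^2\cdot\Theta)\leq C_2\,\delta^{3n/2}(H^2\cdot\Theta).
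\end{equation}

We claim that, for every nef and big class $L$,
\begin{equation}\label{eqhodge}
\frac{|(\xi\cdot L\cdot\Theta)|}{(H\cdot L\cdot\Theta)}\leq2\,\frac{|(\xi\cdot H\cdot\Theta)|}{(H^2\cdot\Theta)}+\left(\frac{|(\xi^2\cdot\Theta)|}{(H^2\cdot\Theta)}\right)^{1/2}.
\end{equation}
Consider the form $\langle\alpha,\beta\rangle:=(\alpha\cdot\beta\cdot\Theta)/(H^2\cdot\Theta)$. By the Hodge index theorem, it is negative semidefinite on $H^\perp$. Write $\xi=aH+\xi'$ and $L=bH+L'$ with $\xi',L'\in H^\perp$. Then $b>0$, $-\langle L',L'\rangle\leq b^2$ and $-\langle\xi',\xi'\rangle=a^2-\langle\xi,\xi\rangle$. The Cauchy--Schwarz inequality gives
$$|\langle\xi,L\rangle|\leq b|a|+b\,(a^2+|\langle\xi,\xi\rangle|)^{1/2},$$
and \eqref{eqhodge} follows.

Let $L_1,\dots,L_{d-1}$ be nef and big. Using \eqref{eqhodge} and \eqref{eqsq}, we replace them by $H$ one at a time. Since $(\xi\cdot H^{d-1})=0$, we obtain
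$$|(\xi\cdot L_1\cdots L_{d-1})|\leq C_3\,\delta^{3n/4}(H\cdot L_1\cdots L_{d-1}).$$
By (D), the two classes $(C_3+1)\delta^{3n/4}H\pm\xi$ are big. Intersecting them with a general full curve and using \eqref{eqproj}, we get the result.
\end{proof}

Let $\bu$ be a nonempty finite set of nonzero rational functions. For a curve $Z$ not contained in their divisors, the number of common zeros of $\bu$ on $C_Z$, counted with multiplicity, is
$$N_{\bu}(Z):=\sum_{c\in C_Z}\max\{0,\ \min_{u\in\bu}\ord_c(u|_Z)\}.$$

\begin{cor}\label{corcontact}
Let $P$ be a pointwise periodic divisor satisfying \eqref{eqpre}, and assume that every $u\in\bu$ vanishes along $P$. There is $\kappa>0$ such that $N_{\bu}(Z)\geq\kappa\deg Z$ for a general full curve $Z$.
\end{cor}

\begin{proof}
Proposition \ref{proprop} for $D=H_1$ gives
$$\deg_1f^{n+1}/\deg_1f^n=\delta+O(\delta^{-n/4}).$$
Hence $\deg_1f^n=O(\delta^n)$.

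Take a model on which every $u\in\bu$ is a morphism to $\P^1$, and on which the scheme-theoretic intersection of their zero divisors is a Cartier divisor $D$. Then $(D\cdot Z)=N_{\bu}(Z)$ for a general full curve. The divisor $(f^n)^*D$ is effective, and its image in $X$ contains $P^{(n)}$. So $c_n(D)\geq\deg P^{(n)}/\deg_1f^n$, and $\limsup c_n(D)>0$ by \eqref{eqpre}. We conclude by Proposition \ref{proprop}, applied with one suitable large $n$.
\end{proof}

\section{Local dynamics along a periodic divisor}\label{secloc}

A periodic point of a self-map of a smooth curve is \emph{parabolic} if the multiplier of its cycle is a root of unity. This property does not change when the map is replaced by an iterate.

The common zeros counted by $N_{\bu}(Z)$ may lie over indeterminacy points of $f$. The next result controls them all the same, once $\bu$ is well chosen.

\begin{pro}\label{protube}
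Let $P$ be a pointwise periodic divisor with $f^M|_P=\id$. Let $\bv$ be a finite set of nonzero rational functions vanishing along $P$. There is a nonempty finite set $\bu$ of nonzero rational functions vanishing along $P$ with the following property. For a general full curve $Z$ and every common zero $c\in C_Z$ of $\bu$,
\begin{enumerate}
\item[(i)] $c$ is periodic under $G:=g_Z^M$, and every point of its $G$-cycle is a common zero of $\bv$;
\item[(ii)] either $c$ is parabolic, or $G(c)=c$ and $\min_{u\in\bu}\ord_c(u|_Z)=1$.
\end{enumerate}
\end{pro}

\begin{proof}[Proof of Proposition \ref{protube}]
Put $F:=f^M$. Choose an affine open subset $W=\Spec R$ of $X$ such that $P\cap W$ is nonempty, smooth, contained in $E_F$, and defined by one equation $\pi$, and such that $\bv\subseteq\pi R$. Since $F$ is \'etale along $P\cap W$ and fixes it pointwise, the function $\la:=F^*\pi/\pi$ is a unit near $P\cap W$. So there is $h\in1+\pi R$ such that, with $R':=R[1/h]$ and $W':=\Spec R'$, the map $F:W'\to W$ is an \'etale morphism and $\la$ is a unit of $R'$. We have
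\begin{equation}\label{eqcong}
F^*\varphi-\varphi\in\pi R'=(F^*\pi)R'\quad\text{for all }\varphi\in R.
\end{equation}

Let $x_1,\dots,x_l$ be nonzero generators of the $\bk$-algebra $R$. Give $\LL:=\bk((s))$ its $s$-adic absolute value. For $\alpha\in W(\LL)$, put $\|\alpha\|:=\max\{1,|x_1(\alpha)|,\dots,|x_l(\alpha)|\}$. For $m\geq1$, put
$$T_m:=\{\alpha\in W(\LL):\ 0<|\pi(\alpha)|<\|\alpha\|^{-m}\}.$$
We write $a\preceq b$ if $|a|\leq\|\alpha\|^e|b|$ for a constant $e$ which depends neither on $\alpha\in T_m$ nor on $m$. In particular, $a\preceq\pi(\alpha)$ implies $|a|<1$ once $m$ is large. So for large $m$ we have $|h(\alpha)|=1$, $T_m\subseteq W'(\LL)$, and $\varphi(\alpha)\preceq1$ for each $\varphi\in R'$.

\begin{lem}\label{lemlift}
For large $m$, every $\alpha\in T_m$ has a preimage $\alpha^-\in W'(\LL)$ under $F$ such that $\varphi(\alpha^-)\preceq1$ for each $\varphi\in R'$.
\end{lem}

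We prove the lemma below. Put $\alpha^+:=F(\alpha)$. Evaluating \eqref{eqcong} at $\alpha$ and at $\alpha^-$, we get
\begin{equation}\label{eqclose}
\varphi(\alpha^\pm)-\varphi(\alpha)\preceq\pi(\alpha)
\end{equation}
for each $\varphi\in R$. In particular $|h(\alpha^\pm)|=1$ for large $m$, so \eqref{eqclose} extends to $\varphi\in R'$. We also have $\la(\alpha)^{\pm1}\preceq1$. Hence we can fix $m$ so large that, for all $\alpha\in T_m$, all $i$ and all $v\in\bv$,
\begin{equation}\label{eqstep}
\begin{gathered}
|v(\alpha)|<1,\qquad |x_i(\alpha^\pm)-x_i(\alpha)|<1,\qquad\|\alpha^\pm\|=\|\alpha\|,\\
|\la(\alpha^\pm)|=|\la(\alpha)|,\qquad|\pi(\alpha^\pm)|=|\la(\alpha)|^{\pm1}|\pi(\alpha)|.
\end{gathered}
\end{equation}
We take $\bu:=\{\pi,\pi x_1^m,\dots,\pi x_l^m\}$.

\medskip
\emph{Proof of (i).} Let $c\in C_Z$ be a common zero of $\bu$. A uniformizer $s$ at $c$ defines a point $\alpha\in Z(\LL)$, and $\alpha\in T_m$. Choose a sign with $|\la(\alpha)|^{\pm1}\leq1$. By \eqref{eqstep}, the operation $\alpha\mapsto\alpha^\pm$ can be repeated indefinitely inside $T_m$. This gives points $\alpha_n$, for $\pm n\geq0$, with $\alpha_0=\alpha$ and $F(\alpha_n)=\alpha_{n+1}$.

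By Lemma \ref{lemsat}, each $\alpha_n$ lies over the generic point of $Z$. So it induces on $\bk(Z)$ a positive multiple of $\ord_{c_n}$ for some $c_n\in C_Z$, and $G(c_n)=c_{n+1}$. The $c_n$ are zeros of $\pi|_Z$, so they form a finite set.

Suppose that $|\la(\alpha)|\neq1$. Then $\|\alpha\|>1$, since $\la(\alpha)^{\pm1}\preceq1$. By \eqref{eqstep}, the ratio $\log|\pi(\alpha_n)|/\log\|\alpha_n\|$ takes infinitely many values. This is impossible, because it depends only on $c_n$. So $|\la(\alpha)|=1$, and we obtain $\alpha_n\in T_m$ and $c_n$ for all $n\in\Z$. Thus $c$ has an infinite backward orbit inside a finite set, and it is periodic. By \eqref{eqstep}, all the $c_n$ are common zeros of $\bv$.

\medskip
\emph{Proof of (ii).} Let $j$ be the period of $c$ under $G$, and let $\tau(s)=\theta s+\cdots$ be the germ of $G^j$ at $c$. Then $\alpha_j=\alpha\circ\tau$. Since $|\pi(\alpha_j)|=|\pi(\alpha)|$, we have $\theta\neq0$. Assume that $\theta$ is not a root of unity.

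If some $x_i(\alpha)$ had a pole of order $b\geq1$, then $|x_i(\alpha\circ\tau)-x_i(\alpha)|<1$ would give $\theta^b=1$. So $\|\alpha\|=1$, and $\alpha$ is a formal branch of $Z$ centered at a point $y\in P\cap W$. Put $a:=\ord_c(\pi|_Z)\geq1$. Comparing leading coefficients in $\pi(\alpha_j)=\pi(\alpha)\prod_{n=0}^{j-1}\la(\alpha_n)$, we get $\theta^a=\la(y)^j$. So $\la(y)$ is not a root of unity.

Write the completed local ring of $X$ at $y$ as $\bk[[y_1,\dots,y_{d-1},\pi]]$. The operator $F^*-1$ acts on $(\pi^n)/(\pi^{n+1})$ as multiplication by $\la^n-1$. This is zero for $n=0$ and invertible for $n\geq1$. By successive approximation, we may therefore change each $y_i$ by a multiple of $\pi$ so that $F^*y_i=y_i$. Then $y_i(\alpha)\in s\bk[[s]]$ is invariant under $\tau$, and hence it is zero.

So the branch of $Z$ defined by $c$ is the formal curve $\{y_1=\dots=y_{d-1}=0\}$. It is smooth and transverse to $P$, which gives $a=1$. It is also $F$-invariant. As distinct points of $C_Z$ define distinct formal branches, we get $G(c)=c$.
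\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlift}]
View $R'$ as an $R$-algebra through $F^*$. By \eqref{eqcong}, the map $R/\pi R\to R'/(F^*\pi)R'$ is an isomorphism. So $R'=R[z]/J$, where the variables $z=(z_1,\dots,z_n)$ are sent into $(F^*\pi)R'$. Hence $J$ contains an ideal
$$J_0=(z_1-\pi Q_1,\dots,z_n-\pi Q_n),\qquad Q_i\in R[z],$$
and $J+(\pi)=(\pi,z)=J_0+(\pi)$. Since $F^*\pi$ is not a zero divisor in $R'$, we get $J=J_0+\pi J$. By Nakayama's lemma, $h'J\subseteq J_0$ for some $h'\in1+\pi R[z]$.

Let $m$ be large and $\alpha\in T_m$. After evaluation at $\alpha$, all coefficients of the polynomials $\pi Q_i$ and $h'-1$ have absolute value less than $1$. So $z\mapsto\pi(\alpha)Q(\alpha,z)$ is a contraction of $\bk[[s]]^n$, and $h'$ does not vanish at its fixed point. This fixed point is therefore a zero of $J$, and it defines a point $\alpha^-\in W'(\LL)$ above $\alpha$. Each $\varphi\in R'$ is a polynomial in $z$ with coefficients in $R$, so $\varphi(\alpha^-)\preceq1$.
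\end{proof}

\section{Proofs of the main results}\label{secproof}

\begin{pro}\label{probounded}
Under Assumption A, there is $\Delta\geq1$ such that a general full curve has degree at most $\Delta$.
\end{pro}

\begin{proof}
By Proposition \ref{proper}, there are pointwise periodic divisors $P_1,\dots,P_{2\delta-1}$ which satisfy \eqref{eqpre} and belong to distinct cycles of $f$. Choose $M$ with $f^M|_{P_i}=\id$ for all $i$.

For $i<l$ and $0\leq j<M$, pick a nonzero rational function $\varphi_{ilj}$ with a zero along $P_l$ and a pole along $f^j(P_i)$. Form finite sets $\bv_1,\dots,\bv_{2\delta-1}$ by putting $\varphi_{ilj}$ in $\bv_l$ and $1/(\varphi_{ilj}\circ f^j)$ in $\bv_i$. The elements of $\bv_i$ vanish along $P_i$. Let $\bu_i$ be given by Proposition \ref{protube} for $(P_i,\bv_i)$.

Let $Z$ be a general full curve, and embed $\bk$ in $\C$. The map $g_Z$ has at most $2\delta-2$ parabolic cycles. Indeed, in genus zero each parabolic cycle attracts a critical point \cite[\S10]{Mi}, and in genus one all cycles are repelling.

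Suppose that, for every $i$, some common zero $c_i$ of $\bu_i$ is parabolic. Then two of these points, say $c_i$ and $c_l$ with $i<l$, lie in the same cycle of $g_Z$. So $c_l=g_Z^j(c')$, where $0\leq j<M$ and $c'$ is in the $g_Z^M$-cycle of $c_i$. By Proposition \ref{protube}(i), the function $\varphi_{ilj}|_Z$ has a zero at $c_l$, while $\varphi_{ilj}|_Z\circ g_Z^j$ has a pole at $c'$. This is a contradiction.

So for some $i$, no common zero of $\bu_i$ is parabolic. By Proposition \ref{protube}(ii), $N_{\bu_i}(Z)$ is at most the number of fixed points of $g_Z^M$, which is at most $(1+\delta^{M/2})^2$. Corollary \ref{corcontact}, applied to the finitely many pairs $(P_i,\bu_i)$, now bounds $\deg Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcurve}]
We may assume that $U\subseteq E_f$. Suppose that the conclusion fails. Some iterate $f^m$ has an invariant polydisc whose points have their $f$-orbits in $U$. The orbit closures given by Proposition \ref{prohilbert} are then curves. Letting $\Omega$ vary, we see that their union is Zariski dense. So Assumption A holds for $f^m$, where $U_0$ is the set of $x$ such that $x,f(x),\dots,f^{m-1}(x)\in U$. The field $\bk(X)^{f^m}$ is finite over $\bk(X)^f$, so we may replace $f$ by $f^m$. Let $\Delta$ be given by Proposition \ref{probounded}.

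We finish with the classical Casoratian argument. Put $K:=\bk(X)^f$. By hypothesis, we can find two affine coordinates $a,b$ for the embedding given by $H$ which are algebraically independent over $K$. Choose $n$ with $N:=\binom{n+2}{2}>n\Delta+1$, and let $s_1,\dots,s_N$ be the monomials of degree at most $n$ in $a,b$.

Let $\Lambda\subseteq\bk(X)^N$ be the $\bk(X)$-span of the vectors $(s_i\circ f^j)_i$, $j\geq0$. It is stable under $f^*$. So $f^*$ fixes its basis in reduced row echelon form, and this basis has entries in $K$. If $\Lambda$ were a proper subspace, a nonzero vector of $K^N$ would be orthogonal to it. This would contradict the linear independence of the $s_i$ over $K$. So some $N\times N$ minor of the matrix $(s_i\circ f^j)$ is nonzero.

This minor does not vanish on a general full curve $Z$. As $Z$ is invariant, the functions $s_i|_Z$ are linearly independent over $\bk$. They define sections of a line bundle of degree $n\deg Z$ on $C_Z$. Hence $N\leq n\Delta+1$, a contradiction.
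\end{proof}

\begin{proof}[Proof of Corollary \ref{corcodim} and Theorem \ref{thmthree}]
Let $U$ be the given open subset. We may assume that $U$ is affine, contained in $E_f$, and disjoint from the finitely many hypersurfaces of Theorem \ref{thmcantat}.

\medskip
Assume first that $d_f\geq2$, and take $x,m,Z$ from Theorem \ref{thmcurve}. The closure of $O_f(x)$ is $S:=\bigcup_{j<m}f^j(Z)$. The degrees of the $m$ maps $f^j(Z)\dashrightarrow f^{j+1}(Z)$ are at most $d_f$, and their product is $d_f^m$. So they all equal $d_f$, and Lemma \ref{lemsat} gives $E_f\cap f^{-1}(S)=E_f\cap S$. Since $S$ meets $U$, it is not a hypersurface. As $\dim S\geq2$, we are done.

\medskip
Assume now that $f$ is birational. Spread $X$, $U$ and $f$ out over a finitely generated $\overline{\Q}$-subalgebra $R\subseteq\bk$. We get a smooth affine $R$-scheme $\mathcal U$, open in a projective $R$-scheme $\mathcal X$, and an open immersion $\phi:\mathcal U\to\mathcal X$ over $R$. View $\phi$ as a birational self-map of the $\overline{\Q}$-variety $\mathcal U$. By the product formula for dynamical degrees \cite{Da}, $\la_1(\phi)\geq\la_1(f)>1$.

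By \cite[Theorem 3.1]{MX}, a dominant rational self-map of a quasi-projective variety over $\overline{\Q}$ has algebraic points with well-defined orbit and with arithmetic degree arbitrarily close to $\la_1$. So there is $y\in\mathcal U(\overline{\Q})$ whose orbit stays in $\mathcal U$ and has exponentially growing height. Along an orbit of an automorphism of a smooth projective curve, heights grow at most quadratically. Hence the closure of $O_\phi(y)$ has dimension at least two.

After an \'etale extension of $R$ inside $\bk$, there is a section of $\mathcal U$ through $y$. It defines a point $x\in U(\bk)$ whose orbit lies in $U$ and specializes to $O_\phi(y)$. The rank of the matrix of values of the monomials of degree at most $n$ on an orbit cannot increase under specialization. Comparing Hilbert functions, we see that the closure $Z$ of $O_f(x)$ has dimension at least two.

If $\dim Z=d-1$, then $f$ permutes the components of $Z$ of this dimension. By Lemma \ref{lemsat}, their union is one of the hypersurfaces of Theorem \ref{thmcantat}. It meets $U$, which is impossible. This proves Corollary \ref{corcodim}. For $d=3$, the only remaining possibility is $Z=X$.
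\end{proof}

\begin{proof}[Proof of Corollary \ref{corspec}]
Let $B'\subseteq B$ be any nonempty open subset over which the fibers are irreducible surfaces. We have $\trd_{\bk}\bk(X)^f=d-2$. So Theorem \ref{thmcurve} gives a point $x$, over some $b\in B'(\bk)$, whose orbit closure has dimension at least two. This closure is contained in $X_b$, so it equals $X_b$.
\end{proof}

\end{document}
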